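\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Analytic non-integrability of magnetic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the billiard in a smooth convex plane domain, in a constant magnetic field weaker than the curvature of the boundary. We prove that if it has a real-analytic, or even meromorphic, first integral, then the domain is a disc. No magnitude of the field is exceptional, and nothing algebraic is assumed about the boundary or the integral. For analytic boundaries the same holds for smooth Bott integrals. This proves the conjecture of Bialy and Mironov for these classical notions of integrability. The proof continues the separatrices of the billiard map to complex time. It also shows that the ellipse is the only smooth oval whose ordinary outer billiard has a meromorphic integral.
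\end{abstract}

\maketitle

\section{\bf Introduction and main results}

\subsection{Birkhoff magnetic billiards}
Let $\Omega$ be a bounded convex plane domain whose boundary $\gamma$ is a $C^\infty$ curve of curvature $k$. In a magnetic field of constant magnitude $\beta$, a unit speed particle runs counterclockwise along Larmor circles of radius $r=1/\beta$ and bounces elastically off $\gamma$. As in \cite{BM}, the field is weak:
$$0<\beta<\min_\gamma k.$$

The disc is the only known integrable table, and the experiments of Robnik and Berry \cite{RB} show chaos already in an ellipse. Bialy and Mironov \cite{BM} conjectured that there are no other integrable tables, either in the polynomial sense or in a broader one.

Results of two kinds support the conjecture. Bialy \cite{B1} proved it when the whole phase space is foliated by non-contractible invariant curves. Bialy and Mironov \cite{BM} proved that a non-circular table has no integral polynomial in velocities, except possibly for finitely many $\beta$. The second result was carried over to surfaces of constant curvature \cite{BM2} and to strong fields \cite{BMS}. For strong fields, Bhandari \cite{Bh} has recently removed the exceptional values.

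Neither method reaches a general analytic integral. The first requires the absence of islands, which an integrable system may well have, as the ordinary billiard in an ellipse shows. The second requires the boundary and the integral to be algebraic. For ordinary billiards, a proof of the Birkhoff conjecture has appeared in the recent preprints \cite{O1,O2}. We use none of their results, but we borrow an important idea from \cite{O1}; see Remark \ref{credit}.

\subsection{Meromorphic and Bott integrals}

\begin{definition}
An \emph{integral} of the magnetic billiard is a non-constant function $\Phi$ on the unit tangent bundle $T_1\Omega$ of the open domain which is constant along billiard trajectories. It is \emph{meromorphic} if it is locally a quotient of two real-analytic functions; invariance is then required where $\Phi$ is defined. It is a \emph{Bott} integral if it is $C^\infty$ and its critical set consists of submanifolds along which the Hessian is transversally non-degenerate. We use the same terms for functions invariant under a map.
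\end{definition}

No regularity is required at the boundary.

\begin{example}
In a disc, the squared distance from the center of the disc to the center of the Larmor circle is an analytic Bott integral.
\end{example}

\subsection{Phase space of magnetic billiard}
Let $J$ be the rotation by $\pi/2$. The Larmor center $\mathcal L(x,v)=x+rJv$ is an analytic submersion, with connected fibers, of $T_1\Omega$ onto the open annulus $\Omega_r$ between the parallel curves $\gamma_{\pm r}=\gamma\pm rJ\dot\gamma$. Reflection defines an area-preserving map $\M$ of $\Omega_r$, see \cite{BM}. The formula $\Phi=F\circ\mathcal L$ identifies meromorphic and Bott integrals $\Phi$ of the flow with integrals $F$ of $\M$ of the same class.

\subsection{Main result and a corollary}

\begin{theorem}\label{main}
Let $\gamma=\partial\Omega$ be a $C^\infty$ curve and $0<\beta<\min k$. If the magnetic billiard in $\Omega$ has a meromorphic integral, then $\Omega$ is a disc. The same conclusion holds if $\gamma$ is real-analytic and the billiard has a Bott integral.
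\end{theorem}

\begin{corollary}
In the ellipse with semi-axes $a>b$, the magnetic billiard has neither a meromorphic nor a Bott integral, for any $0<\beta<b/a^2$.
\end{corollary}

Polynomial integrals are analytic \cite{BM}, so for smooth tables the exceptional magnitudes of \cite{BM} do not occur.

\begin{remark}
In Theorem \ref{main} the integral is given on the whole open phase space. We do not settle the variant of the conjecture in which only a neighborhood of the boundary is assumed integrable. Corners and strong fields are not treated either.
\end{remark}

\subsection{Outer magnetic billiards}
We work with the outer model of \cite{BM}, and now allow $\beta=0$, $r=\infty$. A \emph{$\beta$-circle} is a counterclockwise circle of radius $r$, or an oriented line if $\beta=0$. Let $\Gamma$ be a counterclockwise $C^\infty$ oval of curvature $\kappa>\beta\ge0$. The $\beta$-circles tangent to $\Gamma$ with the same orientation sweep out an annulus, whose interior we denote by $A$. Given $P\in A$, follow such a circle from $P$ to the tangency point, along an arc shorter than $\pi r$, and then go on for the same distance. The endpoint is $T(P)$.

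For $\beta=0$ this is the ordinary outer billiard, and $A$ is the exterior of $\Gamma$. For $\beta>0$ and $\Gamma=\gamma_{+r}$ we have $A=\Omega_r$ and $T=\M$ by \cite{BM}. The radii of curvature of $\gamma$ and $\gamma_{+r}$ add up to $r$, so every $\Gamma$ arises in this way. Thus Theorem \ref{main} is the case $\beta>0$ of the following.

\begin{theorem}\label{outer}
Suppose that $T$ has a meromorphic integral on $A$, or that $\Gamma$ is analytic and $T$ has a Bott integral on $A$. Then $\Gamma$ is a circle if $\beta>0$, and an ellipse if $\beta=0$.
\end{theorem}

For $\beta=0$ this is the analytic case of Tabachnikov's conjecture on outer billiards \cite{T}. Polynomial and rational integrals were treated in \cite{T,GS,G}.

An \emph{invariant circle} will mean a non-contractible simple closed $T$-invariant curve in $A$. We call it \emph{resonant} if its rotation number is rational but not all its points are periodic. Chains of islands are bounded by such circles. Theorem \ref{outer} follows from Bialy's theorems \cite{B1,B2} and the next result, in which the integral is only local.

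\begin{theorem}\label{resonance}
Let $\Gamma$ be analytic, and let $C$ be a resonant circle with rotation number $p/q$. Then $T^q$ has no meromorphic integral in any connected neighborhood of $C$.
\end{theorem}

In complex time, a separatrix is under control in the distant past and in the distant future. The next theorem, which does not involve integrability, recovers what happens in between.

\begin{theorem}\label{chains}
Let $\Gamma$ be analytic, and regard $P_j=T^j(P)$ as functions of $P\in A$. For every $m\ge1$, the coordinates of $P_0$ are rational functions, with constant coefficients, of finitely many of the following: the coordinates of the points $P_j$, $|j|\ge m$, and their partial derivatives of all orders with respect to the coordinates of $P_m$.
\end{theorem}

\begin{remark}\label{credit}
For ordinary billiards it is shown in \cite{O1} that the intermediate lines of a finite chain of reflections depend algebraically on the jets at its ends. This is used there to control monodromy and to continue solutions meromorphically. Our Proposition \ref{algebraic} is the magnetic counterpart. We take from \cite{O1} the plan of its proof, namely to reduce to finitely many jets and let the impacts coalesce, and the idea of using it for continuation. The study of separatrices in complex time is classical, see for instance \cite{U}.
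\end{remark}

Section \ref{coordinates} introduces coordinates, and Section \ref{chainsproof} proves Theorem \ref{chains}. In Section \ref{separatrices} we show that the separatrices of an integrable billiard are rational curves, which proves Theorem \ref{resonance} for $\beta=0$. Section \ref{boundary} treats $\beta>0$. Section \ref{mainproof} deduces Theorems \ref{outer} and \ref{main}.

\section{\bf Coordinates on the phase space}\label{coordinates}

We write $[\cdot,\cdot]$ for the determinant of two vectors. Real points are sometimes written as complex numbers, but complexification always refers to their two Cartesian coordinates. Let $h(\theta)$ be the support function of $\Gamma$, and $\rho=h+h''=1/\kappa$. Put
$$S(t)=\frac{\sin\beta t}{\beta},\qquad V(t)=\frac{1-\cos\beta t}{\beta},$$
with $S=t$, $V=0$ for $\beta=0$. The tangent $\beta$-circles are parametrized by arc length $t$ as
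\begin{equation}\label{c}
c(\theta,t)=e^{i\theta}\bigl(h(\theta)-V(t)+i(h'(\theta)+S(t))\bigr),
\end{equation}
and $T(c(\theta,-t))=c(\theta,t)$ for $0<t<\pi r$. We have
\begin{equation}\label{dc}
c_\theta=e^{i\theta}\bigl(-S+i(\rho-V)\bigr),\qquad c_t=ie^{i(\theta+\beta t)}.
\end{equation}
So both maps $c(\theta,\pm t)$ pull the area form back to
\begin{equation}\label{omega}
\omega=(1-\beta\rho)S(t)\,dt\wedge d\theta=(\kappa-\beta)S(t)\,dt\wedge ds,
\end{equation}
where $s$ is the arc length of $\Gamma$.

We use $(\theta,t)$ as coordinates of $P=c(\theta,-t)\in A$. In these coordinates $T$ is an area-preserving twist map. It has no fixed points, and for $\beta=0$ it has no points of period two. By Birkhoff's theorem its invariant circles are graphs over $\theta$, uniformly Lipschitz in compact parts of $A$ \cite{MF}. By KAM theory, every neighborhood of either end of $A$ contains uncountably many disjoint invariant circles with dense orbits (\cite{BK} for $\beta>0$, \cite{D} for $\beta=0$).

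Recall that a meromorphic function on a surface is an analytic map to $\R\cup\{\infty\}$ away from a discrete set of indeterminacy points.

\begin{lemma}\label{analytic}
If $T$ has a meromorphic integral $F$ on $A$, then $\Gamma$ is analytic.
\end{lemma}

\begin{proof}
The function $\widehat F=F\circ c$ is even in $t$. Fix $\theta_0$. If $\widehat F(\theta_0,\cdot)$ were constant, one level set of $F$ would contain uncountably many disjoint KAM circles, which is impossible. So there is a $t$ such that $F$ is analytic at $c(\theta_0,\pm t)$ and $\widehat F_t(\theta_0,t)\ne0$. For this $t$, the identity
$$F(c(\theta,t))-F(c(\theta,-t))=0$$
is an analytic equation in $(\theta,h,h')$. By (\ref{dc}), $c_t-\beta c_\theta=(1-\beta\rho)ie^{i\theta}$. Hence the derivative of the left side with respect to $h'$ equals $2\widehat F_t/(1-\beta\rho)\neq0$. Thus $h$ solves a regular analytic differential equation near $\theta_0$.
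\end{proof}

From now on $\Gamma$ is analytic. Let $\widehat A$ be the surface of all pairs $(\theta,t)$, where $t$ is taken modulo $2\pi r$ if $\beta>0$. The map $P_0=c(\theta,-t)$ sends $\widehat A$ two-to-one onto the closure of $A$. By (\ref{dc}) and (\ref{omega}) it has a fold along $t=0$, and for $\beta>0$ a second fold along $t=\pi r$. So its covering involution $\sigma$ is analytic. Therefore $T$ extends to the analytic diffeomorphism $T(\theta,t)=\sigma(\theta,-t)$ of $\widehat A$, and $\sigma T\sigma=T^{-1}$. Put $P_j=P_0\circ T^j$ and $(\theta_j,t_j)=T^{j-1}(\theta,t)$. Then
\begin{equation}\label{chain}
P_{j-1}=c(\theta_j,-t_j),\qquad P_j=c(\theta_j,t_j),
\end{equation}
and $P_j\circ\sigma=P_{-j}$.

Along $t=0$ the kernel of $dP_0$ is given by $ds=dt$. This yields the linear terms in
\begin{equation}\label{expansion}
T(s,t)=\Bigl(s+2t+O(t^2),\ t-\frac{2\kappa_s}{3(\kappa-\beta)}\,t^2+O(t^3)\Bigr),
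\end{equation}
and the coefficient of $t^2$ is forced by $T^*\omega=\omega$. It follows that the functions $P_j$ are distinct, and that $d\theta_j\wedge d\theta_l\not\equiv0$ for $j\ne l$.

\section{\bf Proof of Theorem \ref{chains}}\label{chainsproof}

Let $\K$ be the field of fractions of the real-analytic functions on the connected surface $\widehat A$. For a non-empty set $Z\subset\mathbb Z$, let $K_Z\subset\K$ be the field generated over $\R$ by the coordinates of the $P_j$, $j\in Z$, and all their partial derivatives with respect to one of these points. By the chain rule it does not matter which point is chosen. Composition with $T$ maps $K_Z$ onto $K_{Z+1}$, and composition with $\sigma$ maps it onto $K_{-Z}$. We have to prove that $P_0\in K_{\{|j|\geq m\}}$.

\subsection{Two lemmas on chains}
Fix $N\ge2$ and $z\in A$. In the $j$-th reflection (\ref{chain}), $1\le j\le N$, replace $h$ by an analytic family of germs $h_j^\epsilon$ at $\theta_j(z)$, with $h_j^0=h$. Then $P_j,\theta_j,t_j$ become functions of $P_0$ and $\epsilon$. A dot denotes $\partial_\epsilon$ at fixed $P_0$, and $d$ is the differential at fixed $\epsilon$. Put
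$$n_j=\partial_\epsilon h_j^\epsilon,\qquad H_j=\sum_{l=1}^jS(t_l)\,n_l(\theta_l),\qquad H_0=0.$$

\begin{lemma}\label{variation}
For all small $\epsilon$,
\begin{equation}\label{var1}
[\dot P_j,dP_j]=2\,dH_j,
\end{equation}
\begin{equation}\label{var2}
d(H_{j-1}+H_j)=(1-\beta\rho)S\,(\dot t_j\,d\theta_j-\dot\theta_j\,dt_j)+(\rho-V)n_j\,d\theta_j+\beta Sn_j'\,dt_j.
\end{equation}
Here $\rho$ belongs to $h_j^\epsilon$, and the functions on the right are evaluated at $(\theta_j,t_j)$.
\end{lemma}

\begin{proof}
At fixed $(\theta,t)$, the variation of $c$ is $e^{i\theta}(n_j+in_j')$. Denote the right side of (\ref{var2}) by $\Theta_j$. Formulas (\ref{dc}) and (\ref{chain}) give
$$[\dot P_j,dP_j]=\Theta_j+d(Sn_j),\qquad [\dot P_{j-1},dP_{j-1}]=\Theta_j-d(Sn_j).$$
Since $\dot P_0=0$, both claims follow.
\end{proof}

\begin{lemma}\label{abel}
There are an open interval $I$ and a connected open set $U\subset A$ with the following properties. The functions $\theta_1,\dots,\theta_N$ map $U$ to $I$. For every $\theta\in I$, the point $(\theta,t)$ lies in $U$ for all small $t>0$. If $w$ is analytic on $U$, and analytic germs $g_j$ satisfy
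\begin{equation}\label{relation}
\sum_{j=1}^NS(t_j)\,g_j(\theta_j)=w
\end{equation}
near a point of $U$, then the $g_j$ extend analytically to $I$, and (\ref{relation}) holds on $U$.
\end{lemma}

\begin{proof}
We use Abel's method of elimination. A linear differential operator of order at most $d$ with coefficients in $\K$ sends $S(t_j)g(\theta_j)$ to $\sum_{l\le d}a_{jl}\,g^{(l)}(\theta_j)$. This defines a $\K$-linear map from such operators to the space $\K^{N(d+1)}$ of arrays $(a_{jl})$. The covectors $d\theta_j$ are pairwise independent, so a symbol of degree at least $N-1$ can take arbitrary values on them. Hence the image has codimension at most $N(N-1)$. For large $d$ it therefore contains, for each $j$, a nonzero array supported in the $j$-th row. Clearing denominators, we get operators $D_j$ with analytic coefficients such that (\ref{relation}) implies
\begin{equation}\label{ode}
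\sum_{l\le d_j}b_{jl}\,g_j^{(l)}(\theta_j)=D_jw,\qquad b_{jd_j}\not\equiv0.
\end{equation}

Near a generic point $(\theta_*,0)$, each $b_{jd_j}$ is a power of $t$ times a non-vanishing function. Let $I$ be a short interval around $\theta_*$, and let $U$ be the triangle $\{t>0;\ \theta_1,\theta_N\in I\}$ adjacent to this point. By (\ref{expansion}), each $\theta_j:U\to I$ is a surjective submersion whose fibers are intervals. So it has an analytic section through any given point. Along this section, (\ref{ode}) is a linear differential equation for $g_j$ with no singular points on $I$. Thus $g_j$ extends to $I$, and (\ref{relation}) persists by analyticity.
\end{proof}

\subsection{Algebraic dependence on the ends}

\begin{proposition}\label{algebraic}
For $0<j<N$, the point $P_j$ is algebraic over $K=K_{\{0,N\}}$.
\end{proposition}

\begin{proof}
1) For $l\ge1$, let $L_l$ be the field generated over $\R$ by
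$$\cos\theta_j,\ \sin\theta_j,\ S(t_j),\ V(t_j),\ h(\theta_j),\dots,h^{(l)}(\theta_j),\qquad 1\le j\le N,$$
and let $L=\bigcup L_l$. The points $P_0,\dots,P_N$ have coordinates in $L_1$, and the first derivatives of $\theta_j,t_j$ with respect to $P_0$ lie in $L_2$. So $L$ is closed under differentiation and contains $K$. We first show that $L$ is finitely generated over $K$.

For $l\ge2$, the derivatives of order $l$ of $P_N$ are affine functions of the $N$ quantities $h^{(l+1)}(\theta_j)$, with coefficients in $L_l$. The same formulas hold for $N$ unrelated germs $h_j$. So their linear part at a point $z$ can be read off from (\ref{var1}) with $n_j=a_j(\theta-\theta_j(z))^{l+1}$. The leading term of $H_N$ at $z$ is then the binary form $\sum a_jS(t_j)(d\theta_j)^{l+1}$. For $l\geq N$ and generic $z$, it vanishes only if all $a_j=0$. The linear part is thus injective, and $h^{(l+1)}(\theta_j)\in KL_l$ for $l\ge N$. Hence $L=KL_N$.

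2) Suppose that $L$ is not algebraic over $K$. Choose a transcendence basis $y=(y_1,\dots,y_d)$ among the generators, and a primitive element of $L$ over $K(y)$. Write $P_0=x=(x_1,x_2)$, and take a generic point $z$ of the set $U$ from Lemma \ref{abel}. The finitely many elements of $L$ that we need then become real-analytic functions of independent variables $(x,y)$ near $(x(z),y(z))$. Identities in $L$ become identities in $(x,y)$, because $y$ is algebraically independent over $K$.

In particular, the equations $\partial y/\partial x_\alpha=R_\alpha(x,y)$ satisfied by $y$ form a completely integrable system. By the Frobenius theorem it has real-analytic solutions $y^\epsilon$ with $y^\epsilon(z)=y(z)+(\epsilon,0,\dots,0)$. Substituting $y^\epsilon$ deforms the generators of $L$ and leaves $P_0$ and $P_N$ unchanged. It preserves the relations (\ref{chain}) and
$$\cos^2\theta_j+\sin^2\theta_j=1,\qquad \beta(S^2+V^2)=2V,\qquad d\bigl(h^{(l)}(\theta_j)\bigr)=h^{(l+1)}(\theta_j)\,d\theta_j.$$
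By the last relation, the deformed $h(\theta_j)$ is a function $h_j^\epsilon$ of the deformed $\theta_j$, and the deformed $h^{(l)}(\theta_j)$ are its derivatives.

We have obtained a real deformation as in Lemma \ref{variation}, with $\dot P_N=0$. At $\epsilon=0$ the $n_j$ do not all vanish identically. Otherwise (\ref{var2}) would give $\dot\theta_j=\dot t_j=0$, and so $\dot y=0$.

3) By (\ref{var1}), $H_N$ depends on $\epsilon$ only. At $\epsilon=0$, with $m_j=\partial_\epsilon^2h_j^\epsilon$, this gives
\begin{equation}\label{first}
\sum_j S(t_j)n_j(\theta_j)=const,
\end{equation}
\begin{equation}\label{second}
\sum_j \Bigl(S(t_j)m_j(\theta_j)+\cos(\beta t_j)\,n_j(\theta_j)\,\dot t_j+S(t_j)n_j'(\theta_j)\,\dot\theta_j\Bigr)=const.
\end{equation}
Lemma \ref{abel} and (\ref{first}) extend the $n_j$ to $I$. Then (\ref{var2}) extends $\dot t_j$ and $\dot\theta_j$ to $U$. A second application of Lemma \ref{abel} extends the $m_j$ to $I$, and (\ref{second}) to $U$.

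Now fix $\theta\in I$ and let $t\to0$. The functions $H_j$ are analytic across $t=0$ and vanish there. So (\ref{var2}) gives
$$\dot t_j=-\frac{n_j(\theta)}{(\kappa-\beta)\,t}+O(1),\qquad \dot\theta_j=O(1/t).$$
The left side of (\ref{second}) is therefore
$$-\frac{1}{(\kappa-\beta)\,t}\sum_jn_j(\theta)^2+O(1).$$
The $n_j$ are real, so they all vanish. This contradicts 2).
\end{proof}

\subsection{From algebraic to rational}
Let $\ee$ be the unit tangent vector at $P_0$ of the arc $P_0P_1$. As a field on the plane of $P_0$, it satisfies
\begin{equation}\label{hopf}
\ee\cdot\ee=1,\qquad (\ee\cdot\nabla)\ee=\beta J\ee.
\end{equation}
In our coordinates $\ee=-\partial_t$, so (\ref{omega}) gives $\operatorname{div}\ee=-\cos(\beta t)/S(t)$. Hence
\begin{equation}\label{next}
P_1=P_0+2\,\frac{\beta J\ee-(\operatorname{div}\ee)\,\ee}{\beta^2+(\operatorname{div}\ee)^2}.
\end{equation}
In the next lemma, $(s,y)$ are normal coordinates near $\Gamma$, with $y$ the outward distance.

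\begin{lemma}\label{puiseux}
Let a complex solution of (\ref{hopf}) be given by a convergent Puiseux series in $y$, with coefficients analytic in $s$ and finitely many negative exponents. Then, near a generic point of $\Gamma$, either it is analytic in $(s,y)$, or it is one of the four direction fields of $\beta$-circles tangent to $\Gamma$. (The orientations at the tangency agree or are opposite, and the tangency lies ahead or behind.)
\end{lemma}

\begin{proof}
Write the solution as $\cos\psi\,\Gamma_s+\sin\psi\,J\Gamma_s$. The equation becomes
$$\frac{\cos\psi}{1+\kappa y}\,(\psi_s+\kappa)-\sin\psi\;\psi_y=\beta.$$
If $e^{i\psi}$ had leading exponent $\nu\ne0$, the last term on the left would have order $y^{-|\nu|-1}$ and could not cancel. So $\psi$ is itself a Puiseux series $\psi_0(s)+o(1)$.

Suppose $\sin\psi_0\not\equiv0$. The least non-integer exponent $\nu$ of $\psi$ would produce a single term of order $y^{\nu-1}$. So there is no such exponent, and $\psi$ is analytic.

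Otherwise $\cos\psi_0=\pm1$. Since $\kappa\neq\pm\beta$, we have $\psi=\psi_0+a(s)y^\nu+\cdots$ with $a\not\equiv0$, and the leading terms force $\nu=1/2$, $a^2=2(\kappa\mp\beta)$. Two solutions with the same $\psi_0$ and $a$ coincide, since a difference of order $y^{\nu}$, $\nu>1/2$, would leave a single term of order $y^{\nu-1/2}$. So there are at most four such solutions, and the lemma lists four.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chains}]
It suffices to prove, for each $N\geq2$, that $P_1$ has coordinates in
$$K=K_{\{j\le0\}\cup\{j\ge N\}}.$$
Indeed, shifting indices then gives $P_{-m+1},P_{-m+2},\dots,P_0\in K_{\{|j|\ge m\}}$ one after another.

Suppose this fails. By Proposition \ref{algebraic}, $P_1$ is algebraic over $K$, and hence so is $\ee$. So the pair $(P_1,\ee)$ has a conjugate $(P',\ee')$ over $K$, in an algebraic closure of $\K$, with $P'\ne P_1$. Derivations extend uniquely to algebraic extensions, so $(P',\ee')$ satisfies (\ref{hopf}) and (\ref{next}). Put $K^*=K_{\{j\le-N\}\cup\{0\}}$. We claim that
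\begin{equation}\label{conjugate}
P_1\text{ and }P_{-1}\text{ satisfy the same polynomial equations over }K^*.
\end{equation}

Since $\ee'$ is algebraic over $\K$, we may realize it as a convergent Puiseux series at a generic point of the fold $t=0$. Lemma \ref{puiseux} leaves three cases.

(a) The field $\ee'$ is tangent to $\Gamma$ with the same orientation. Then it is $\ee$ or $\ee\circ\sigma$. As $P'\neq P_1$, we get $P'=P_{-1}$, and (\ref{conjugate}) holds.

(b) The field $\ee'$ is an analytic function of $P_0$. Then it is $\sigma$-invariant on a connected $\sigma$-invariant neighborhood of the chosen point of $\widehat A$.

(c) The field $\ee'$ is tangent to $\Gamma$ with the opposite orientation. For $\beta=0$, formula (\ref{next}) is even in $\ee$, and we are back in (a). For $\beta>0$, the circles touch $\Gamma$ externally. Their halves are given by (\ref{c}) with $-\beta$ in place of $\beta$. By (\ref{omega}), each of the two families of halves analytically foliates the exterior annulus $0<y<2r$. This annulus contains $\overline A\setminus\Gamma$, because each point of $\overline A$ lies on a circle of radius $r$ enclosing $\Gamma$. So $\ee'$ extends from the side $t>0$ to a $\sigma$-invariant analytic field on the connected set $\widehat A\setminus\{t=0\}$.

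In cases (b) and (c), then, $P'$ is a $\sigma$-invariant meromorphic function on a connected $\sigma$-invariant open set. Let $R$ be a polynomial over $K^*$, and let $R^\sigma$ be obtained by composing its coefficients with $\sigma$. Both $R$ and $R^\sigma$ have coefficients in $K$. Hence
$$R(P_1)=0\iff R(P')=0\iff R^\sigma(P')=0\iff R^\sigma(P_1)=0,$$
and the last equation is equivalent to $R(P_{-1})=0$. This proves (\ref{conjugate}).

By Proposition \ref{algebraic}, $P_{-1}$ is algebraic over $K^*$. By (\ref{conjugate}), so is $P_1$. Thus $P_1$ is algebraic over $K_{\{j\le0\}}$. By shifting and induction, all the $P_j$ are algebraic over $K_{\{j\le0\}}$. Shifting (\ref{conjugate}) shows that $P_{j+1}$ and $P_{j-1}$ are conjugate over this field for all $j\ge N$. So $P_{N-1}$ has infinitely many distinct conjugates, a contradiction.
\end{proof}

\section{\bf Separatrices in complex time}\label{separatrices}

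We begin the proof of Theorem \ref{resonance}. Let $C$ be a resonant circle with rotation number $p/q$, and put $f=T^q$. A \emph{gap} is a component of the complement in $C$ of the fixed points of $f$. On a gap $\Sigma$, all orbits of $f$ go from one endpoint $O$ to the other endpoint $O'$. Here $O\neq O'$, since otherwise $T$ would fix $O$.

Near a hyperbolic fixed point of $f$ with positive multipliers, Moser's theorem \cite{M} provides analytic area-preserving coordinates in which
$$f(\xi,\eta)=(\mu\xi,\mu^{-1}\eta),\qquad \mu=\mu(\xi\eta)>1.$$

\begin{lemma}\label{moser}
In these coordinates, an $f$-invariant meromorphic germ is a function of $\xi\eta$. The transversal Taylor series of an $f$-invariant $C^\infty$ germ along both axes is one and the same formal series in $\xi\eta$.
\end{lemma}

\begin{proof}
If the expansion in powers of $\eta$ starts with $a(\xi)\eta^n$, then $a(\mu(0)\xi)=\mu(0)^na(\xi)$. So $a=const\cdot\xi^n$. Subtract this term and repeat. The other axis is treated in the same way, and both series equal the expansion at the origin.
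\end{proof}

In this section and the next we assume, for contradiction, that $f$ has a meromorphic integral $F$ near $C$.

\subsection{The flow along a gap}
First, $F$ is constant on each gap $\Sigma$. This is clear unless $O'$ is an indeterminacy point, and the following argument covers that case too. Take a small disc around $O'$. By the coarea formula, for almost every value $a$ the Hamiltonian flow of $F$ runs through the part of $\{F=a\}$ in this disc in finite total time. If $F|_\Sigma$ were not constant, it would take such a value at some point $X$. The level set has finitely many half-branches at $O'$, so an iterate $f^k$ preserves each of them. The points $f^{kn}(X)$ then cut one half-branch into infinitely many arcs of equal duration, which is impossible.

After a M\"obius change of $F$ we have $F=0$ on $\Sigma$. The singular points of the complex curve $\{F=0\}\cup\{F=\infty\}$ that lie on $\Sigma$ form a finite $f$-invariant set, so there are none. Hence $F=\pm E^n$ near $\Sigma$, where $E$ is analytic, $dE\ne0$ and $E\circ f=E$. We choose the sign of $E$ so that its Hamiltonian flow goes from $O$ to $O'$.

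Parametrize a transversal to $\Sigma$ by $E$, and let $\Pi(\tau,E)$ be its image under the flow at time $\tau$. The flow commutes with $f$. So $\Pi$ is analytic near $\R\times\{0\}$, has Jacobian $\pm1$, and satisfies
\begin{equation}\label{shift}
f(\Pi(\tau,E))=\Pi(\tau+\ell(E),E),\qquad \ell(0)>0.
\end{equation}

\begin{proposition}\label{rational}
The map $\Pi$ extends meromorphically to a neighborhood of $\CC\times\{0\}$. The points $O$ and $O'$ are hyperbolic, and
$$\Pi(\tau,0)=W(e^{\lambda\tau}),\qquad\lambda>0,$$
where $W$ is a rational curve with $W(0)=O$, $W(\infty)=O'$. Both unstable branches of $O$ end at $O'$.
\end{proposition}

\begin{proof}
1) Near $O$, the gap is the part $\zeta>0$ of an irreducible branch of the complex curve $\{F=0\}$, with a real uniformizing parameter $\zeta$. The map $f$ induces a holomorphic germ $\varphi(\zeta)$.

Write $F=\pm g^nw$, where $g$ is a reduced equation of the branch. Along the branch, the Hamiltonian field of $E$ is $w^{1/n}$ times that of $g$. So it has the form $\zeta^\alpha u(\zeta)\partial_\zeta$, with $\alpha$ rational, $u$ holomorphic and $u(0)\neq0$. The time from $\zeta$ to $\varphi(\zeta)$ is the constant $\ell(0)$. It is also comparable to $\zeta^{-\alpha}(\varphi(\zeta)-\zeta)$. Hence $\alpha$ is the order of $\varphi(\zeta)-\zeta$, a positive integer.

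If $\alpha=1$, then $\varphi'(0)>1$. So $O$ is hyperbolic, and the branch is its unstable manifold. The trajectory $\zeta(\tau)$ is a holomorphic function of $e^{\lambda\tau}$, $\lambda=u(0)$, with a simple zero at the origin.

If $\alpha>1$, then in a variable $Y=-const\cdot\zeta^{1-\alpha}$ we have $dY/d\tau=1+O(\zeta)$. So $\zeta(\tau)$ continues to a sector $\{|\tau|>R,\ |\arg(-\tau)|<2\pi\}$ and tends to $0$ at infinity in it.

In both cases the trajectory continues to a left half-plane, and it tends uniformly to $O$ as $\re\tau\to-\infty$. The same holds at $O'$ with a right half-plane. By holomorphic dependence on initial data, $\Pi$ is holomorphic near $\{|\re\tau|>R\}\times\{0\}$ for some $R$.

2) Fix $R'>R$, and let $m$ be a large multiple of $q$. For $j=lq+k$ with $0\le k<q$, formula (\ref{shift}) gives
$$P_j\circ\Pi(\tau,E)=T^k\bigl(\Pi(\tau+l\ell(E),E)\bigr).$$
If $|j|\ge m$, the right side is holomorphic near $\{|\re\tau|<R'\}\times\{0\}$, because the argument of $T^k$ is close to $O$ or $O'$. The derivatives with respect to $P_m$ are holomorphic there too, since $P_m\circ\Pi$ has Jacobian $\pm1$. By Theorem \ref{chains}, $\Pi=P_0\circ\Pi$ is meromorphic near this set.

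As $R'$ is arbitrary, the first claim follows. Since $\Pi$ is holomorphic at real points, $\Pi(\cdot,0)$ is a meromorphic function on $\CC$. It agrees with the continuations found in 1).

3) If $\alpha>1$, then 1) shows that $\Pi(\tau,0)\to O$ as $\tau\to+\infty$. This contradicts $O'\ne O$. So $O$ is hyperbolic, and likewise $O'$. Consequently $\Pi(\tau,0)=W(e^{\lambda\tau})$ with $W$ meromorphic on $\CC$. The curve $W$ tends to $O'$ at infinity, so it is rational.

Near $0$, and hence on all of $\R$, $W$ is a linearizing parametrization of the unstable manifold of $O$. Its limits at $+\infty$ and $-\infty$ both equal $O'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resonance} for $\beta=0$]
We use three facts from Aubry--Mather theory \cite{Ba,MF}. Orbits on an invariant circle are minimizing. The minimizing periodic points of type $p/q$ form a closed, cyclically ordered invariant set. Neighbors in this set are joined by heteroclinic orbits in both directions.

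The point $O$ belongs to this set and, being hyperbolic, is isolated in it. So its unstable manifold contains orbits tending to each of its two neighbors. By Proposition \ref{rational}, both neighbors equal $O'$. The set is therefore $\{O,O'\}$, and $T^2(O)=O$. But for $\beta=0$ there are no such points.
\end{proof}

\subsection{The neighboring levels}

\begin{proposition}\label{global}
The curve $\Gamma$ is algebraic. There is a non-constant $G\in\K$ with $G\circ f=G$, whose Hamiltonian trajectories through the points of some open subset of $A$ are meromorphic functions of time on $\CC$.
\end{proposition}

\begin{proof}
1) Apply Proposition \ref{rational} to the gap $T(\Sigma)$. A linearizing parametrization is unique up to scale, so $T\circ W$ is rational. The tangency point is the midpoint of the arc from $W$ to $T\circ W$. It is thus an algebraic function of the parameter, and it is not constant because $C$ is a graph. So $\Gamma$ is algebraic.

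2) The ends of gaps are isolated points of the analytic set of fixed points of $f$, so there are finitely many of them. Hence $C$ consists of hyperbolic points $O_1,\dots,O_N$ and the gaps between them.

All gaps are traversed in the same direction. Otherwise two gaps would leave the same point, and by Proposition \ref{rational} they would end at the same point. Then $f|_C$ would have a unique repelling point, which $T$ would fix. So we may let the gap $\Sigma_j$ go from $O_j$ to $O_{j+1}$, with indices modulo $N$.

By Lemma \ref{moser}, $F$ has the same value and the same order on adjacent gaps. So the functions $E$ fit together into one analytic function near $C$. Near $O_j$ it is a function of $\xi\eta$ with a simple zero, and its flow is
\begin{equation}\label{linear}
(\xi,\eta)\mapsto(e^{\lambda_j(E)\tau}\xi,\ e^{-\lambda_j(E)\tau}\eta),\qquad \lambda_j(0)>0.
\end{equation}

3) Let $\Pi_j$ be the map $\Pi$ of the gap $\Sigma_j$. Fix a large $R$, and let $E\neq0$ be small and real. By Proposition \ref{rational} and compactness, $\Pi_j(\cdot,E)$ is meromorphic near the rectangle $|\re\tau|\le R$, $|\im\tau|\le2\pi/\lambda_j(0)$. Near the left edge it is given by (\ref{linear}). So it has the period $2\pi i/\lambda_j(E)$ and is meromorphic in the whole strip $|\re\tau|\le R$.

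Near the right edge it is a trajectory of the flow (\ref{linear}) at $O_{j+1}$. Since $\xi\eta\ne0$, that formula continues it across a further vertical strip, until $|\xi|$ reaches the value that it has on the left edge of $\Pi_{j+1}(\cdot,E)$. There the two trajectories differ by a complex shift of time. After $N$ such steps we return to $\Pi_j(\cdot,E)$, shifted by a number with positive real part. Thus the coordinates of $\Pi_j(\cdot,E)$ are elliptic functions with a common lattice. In particular, this trajectory lies on an irreducible algebraic curve.

4) Fix one gap. The curve of level $E$ has degree at most $D$ exactly when the Wronskian in $\tau$ of the monomials of degree at most $D$, evaluated on $\Pi(\tau,E)$, vanishes identically. By analyticity this happens either for all small $E$ or only for a discrete set of them. So there is a $D$ such that the degree equals $D$ outside a discrete set.

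Let $P_0$ lie near a point of the gap, on a level of degree $D$. The $D^2+1$ points $P_0,P_q,\dots,P_{D^2q}$ are distinct and lie on the curve of that level. By B\'ezout's theorem, its equation is, up to a factor, the only polynomial of degree at most $D$ vanishing at these points. By Cramer's rule, the ratios of its coefficients are rational functions of these points, so they belong to $\K$. Along the gap they depend only on $E$, and they are not all constant.

Let $G$ be a non-constant ratio. The identity $G\circ f=G$ holds on an open set, hence everywhere. Near the gap, the trajectories of $G$ are those of $E$ up to a linear change of time.
\end{proof}

\section{\bf The flow on the boundary}\label{boundary}

We now carry the meromorphy of the trajectories from the separatrix to $\Gamma$. The tool is the following form of the theorem of Levi and Rothstein, whose proof we recall.

\begin{lemma}\label{levi}
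Let $B\subset\CC^2$ be a domain, and let $\phi(\tau,X)$ be holomorphic in $\{|\tau|<\delta\}\times B$. If $\phi(\cdot,X)$ extends meromorphically to $\CC$ for all $X$ in a non-pluripolar set, such as an open subset of $\R^2$, then it does so for all $X\in B$.
\end{lemma}

\begin{proof}
Write $\phi=\sum a_n(X)\tau^n$. Let $R_j(X)$ be the largest radius in which $\phi(\cdot,X)$ is meromorphic with at most $j$ poles. Hadamard's formula \cite{H} reads
$$u_m:=-\frac1m\sum_{j=0}^{m-1}\log R_j=\limsup_{n\to\infty}\frac1{mn}\log\bigl|\det(a_{n+k+l})_{0\le k,l<m}\bigr|.$$
The $u_m$ decrease, and their limit is $-\infty$ exactly when $\phi(\cdot,X)$ is meromorphic on $\CC$. Their upper regularizations $u_m^*\geq u_m$ are plurisubharmonic or identically $-\infty$, and they equal $u_m$ outside a pluripolar set \cite{BT}. The decreasing limit of the $u_m^*$ is $-\infty$ on a non-pluripolar set, hence everywhere.
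\end{proof}

\begin{proposition}\label{lazutkin}
Parametrize $\Gamma$ by a time $\tau$ in which the speed $v$ satisfies
\begin{equation}\label{remarkable}
v^3(\kappa-\beta)=1.
\end{equation}
Then $\Gamma(\tau)$ extends meromorphically to $\CC$.
\end{proposition}

With $v=|\nabla F|$, relation (\ref{remarkable}) is the ``remarkable equation'' of \cite{BM}.

\begin{proof}
Extend $G$ to a connected complex neighborhood of $A$, and remove the zeros of its denominator. The remaining set is connected. Applying Lemma \ref{levi} along chains of small balls, we see that the trajectory of $G$ through each of its points is meromorphic on $\CC$.

Near a generic point of the fold, write $G=g(s)t^n+O(t^{n+1})$ with $g\neq0$. By (\ref{expansion}), invariance under $f$ gives
$$\frac{g_s}{g}=\frac n3\,\frac{\kappa_s}{\kappa-\beta}.$$
If $n=0$, then $g$ is constant, and we subtract it from $G$. So, after rescaling, we may assume that $n\ne0$ and $g=(\kappa-\beta)^{n/3}$. Then
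$$H=\tfrac12G^{2/n}=\tfrac12(\kappa-\beta)^{2/3}t^2+O(t^3)$$
is analytic near this point. By (\ref{omega}), its Hamiltonian field is analytic too. On $t=0$ the field equals $\pm(\kappa-\beta)^{-1/3}\partial_s$.

For $t>0$, the trajectories of $H$ are those of $G$ up to a linear change of time. Apply Lemma \ref{levi} to the composition of $P_0$ with the flow of $H$, with $X=(s,t)$. Setting $t=0$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resonance} for $\beta>0$]
Write $\Gamma(\tau)=(x_1,x_2)$, and let a dot now denote $d/d\tau$. The functions
$$v^2=\dot x_1^2+\dot x_2^2,\qquad w=\frac{\dot x_1+i\dot x_2}{\dot x_1-i\dot x_2}$$
are meromorphic on $\CC$. By (\ref{remarkable}),
\begin{equation}\label{log}
\frac{\dot w}{2iw}=\kappa v=\beta v+\frac1{v^2}.
\end{equation}
Since $\beta\ne0$, the function $v$ itself is meromorphic. It has no zeros, because a logarithmic derivative has only simple poles.

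The functions $v,\dot v,w,\dot w$ are algebraic on the algebraic curve $\Gamma$. So each of $v$ and $w$ satisfies a polynomial equation $R(u,\dot u)=0$. By a theorem of Weierstrass (see \cite{ELN}), a meromorphic solution of such an equation is elliptic, rational, or rational in an exponential. Our functions have a real period. So each is constant, elliptic, or rational in $e^{ia\tau}$ for some real $a$.

Suppose that $v$ is not constant. Having no zeros, it is not elliptic. So it is a rational function of $e^{ia\tau}$ whose zeros lie at $0$ or $\infty$. Thus $v\to0$ uniformly as $\im\tau$ tends to one of $\pm\infty$, and by (\ref{log}), $\dot w/w\to\infty$ uniformly. This is impossible. If $w$ is elliptic, then $\dot w/w$ is doubly periodic. If $w$ is rational in an exponential, then $\dot w/w$ has a finite limit.

So $v$ is constant, and $\Gamma$ is a circle by (\ref{remarkable}). But then $T$ commutes with rotations and has no hyperbolic periodic points, contrary to Proposition \ref{rational}.
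\end{proof}

\section{\bf Proof of the Main Theorem \ref{main}}\label{mainproof}

We prove Theorem \ref{outer}, which contains Theorem \ref{main}. Let $F$ be the integral. By Lemma \ref{analytic}, $\Gamma$ is analytic under either hypothesis.

\begin{lemma}\label{none}
There are no resonant circles.
\end{lemma}

\begin{proof}
For meromorphic $F$ this is Theorem \ref{resonance}. Let $F$ be a Bott integral and $C$ a resonant circle. We construct an analytic integral of $f=T^q$ near $C$.

By continuity, $F$ is constant on the closure of each gap $\Sigma$. Suppose that an end $O$ of $\Sigma$ is a regular point of $F$, or lies on a critical curve. Then $F-F(O)=\pm E^n$ near $O$, with $n\in\{1,2\}$, $dE\neq0$ and $E\circ f=E$. The flow of $E$ commutes with $f$, so it carries $O$ to fixed points inside $\Sigma$. This is absurd.

So $O$ is a non-degenerate saddle of $F$, and $dF\ne0$ on $\Sigma$. On $\Sigma$ the map $f$ is a nonzero time shift of the flow of $F$, so $O$ is hyperbolic for $f$. As before, $C$ consists of finitely many hyperbolic points $O_j$ and gaps. We may assume $F|_C=0$.

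Let $E_j=\xi\eta$ in Moser's coordinates at $O_j$. It extends analytically along the two adjacent gaps by invariance. By Lemma \ref{moser}, the transversal Taylor series of $F$ along these gaps is $g_j(E_j)$, where $g_j$ is an invertible formal series. So
$$E_{j+1}=(g_{j+1}^{-1}\circ g_j)(E_j)$$
formally along the gap between $O_j$ and $O_{j+1}$. Both $E_j$ and $E_{j+1}$ are analytic coordinates on a transversal to this gap. Hence $g_{j+1}^{-1}\circ g_j$ converges, and the identity holds near the gap. It follows that all the series $g_1^{-1}\circ g_j$ converge, and that the functions $(g_1^{-1}\circ g_j)(E_j)$ fit together into an analytic integral of $f$ near $C$. This contradicts Theorem \ref{resonance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{outer}]
Distinct invariant circles are disjoint. Indeed, suppose that two of them meet, and replace them by their upper and lower envelopes, which are also invariant. The components of the region between them are permuted by $T$. Area is preserved, so each component, and each of its corners, is periodic. The two circles thus have the same rational rotation number $p/q$. By Lemma \ref{none}, the lift of $T^q$ shifts both of them by $2\pi p$. But by the twist property, of two distinct points of these circles with the same $\theta$, the upper one advances strictly further. This is a contradiction.

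The union of the invariant circles is closed, by the uniform Lipschitz bound, and the circles approach both ends of $A$. Suppose that the union is not all of $A$. Then two disjoint invariant circles bound an annulus which contains no other one. In such a Birkhoff zone the topological entropy is positive \cite{A}, so there is a horseshoe \cite{K}.

Choose a periodic point of the horseshoe which is not an indeterminacy point of $F$. Replacing $F$ by $1/F$ if necessary, we may assume that $F$ has a finite value $a$ there. Then $F=a$ on the unstable manifold of this point. Infinitely many sheets of that manifold accumulate on its local piece, so all derivatives of $F-a$ vanish at the point. This is impossible both for a meromorphic and for a Bott integral.

Thus $A$ is foliated by invariant circles, that is, the billiard is totally integrable. Bialy proved that a totally integrable magnetic billiard with $0<\beta<\min k$ is circular \cite{B1}, and that a totally integrable ordinary outer billiard is elliptic \cite{B2}. This proves Theorems \ref{outer} and \ref{main}.
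\end{proof}

\end{document}
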